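\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mint}{\mathop{\int\hskip -1.05em -\,\!\!\!}\nolimits}

\begin{document}

\title{Partial regularity for Skyrme type problems\\ in critical and supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
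We prove that minimizers of the Skyrme energy $\int |Du|^2+|\Lambda_2Du|^2$ are smooth on an open set of full measure, in every dimension and for every closed target manifold. The same holds for all strongly quasiconvex integrands with this growth and, in dimension four, for integrands growing quadratically in the minors of every order. The main tool is an extension theorem from $\Sp^3$ to the four-dimensional ball, where the quartic term is critical. The extension is built by an infinite iteration. At each stage a contraction of the target space, obtained by optimal transport, removes all the area carried by a two-dimensional skeleton.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the interior regularity of minima of integrals
\begin{equation}\label{genF}
\mathcal F(w,\Omega):=\int_\Omega F(Dw)\,dx
\end{equation}
whose growth is governed by the minors of the gradient, when competitors are required to lie in a manifold. The leading example is the Skyrme energy
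\begin{equation}\label{skyrme}
\mathcal S(w,\Omega):=\int_\Omega \left(|Dw|^2+|\Lambda_2Dw|^2\right)dx .
\end{equation}
Throughout, $\Omega\subset\R^n$ is open, $n,N\ge2$, and $\Lambda_j\xi$ is the matrix of the $j\times j$ minors of $\xi$. The target $\N$ is either a smooth compact submanifold of $\R^N$ without boundary, or $\R^N$ itself. By Nash's theorem this includes every closed Riemannian manifold.

For $n=3$, the choices $\N=\Sp^3$ and $\N=\Sp^2$ give the models of Skyrme \cite{Sk} and Faddeev \cite{FN}. The same energy makes sense for any domain and target; see Eells \& Sampson \cite{ES} and Manton \cite{Ma}. Its existence theory is well developed \cite{AK,Es,LY}, but little is known about the regularity of the resulting minimizers. Smoothness is posed as an open problem in \cite{AK}, and the lack of a regularity theory like the one for harmonic maps is pointed out in \cite{Ko}. For harmonic and $p$-harmonic maps that theory is due to Schoen \& Uhlenbeck \cite{SU}, Hardt \& Lin \cite{HL} and Luckhaus \cite{Lu}.

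For quasiconvex integrands with standard growth, partial regularity goes back to Evans \cite{Ev}; constrained problems are treated by Hopper \cite{Ho}. The integrand in \eqref{skyrme} is polyconvex in the sense of Ball \cite{Ba}. However, it grows quadratically on matrices of rank one and quartically in other directions, and this gap is too large for the theory of $(p,q)$-growth \cite{Sc}. The closest earlier results are those of Fusco \& Hutchinson \cite{FH} on unconstrained polyconvex energies controlled by powers of the minors, extended to degenerate integrands by Esposito \& Mingione \cite{EM}. When $n\ge3$ their approach needs the gradient to be integrable with an exponent larger than $n-1$, so that maps are continuous on almost every sphere. For $n=N=3$, Carozza \& Passarelli di Napoli \cite{CP} treat a quadratic leading term together with subquadratic functions of the minors, and a limit case for weak local minimizers. None of these results applies to \eqref{skyrme} when $n\ge4$. This is the range we are interested in.

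\subsection{Partial regularity}

We fix an integer $k\ge2$ and, for a matrix $\xi$ with $N$ rows and any number of columns, we set
\[
H(\xi):=\sum_{j=1}^k|\Lambda_j\xi|^2 .
\]
We write $W^{1,H}(U)$ for the class of maps $w\in W^{1,2}(U,\R^N)$ with $H(Dw)\in L^1(U)$. This class is not a linear space. The integrand $F\in C^\infty(\R^{N\times n})$ is assumed to satisfy
\begin{equation}\label{assF}
\begin{cases}
\ |F(\xi)|+|\partial F(\xi)|+|\partial F(\xi)\,\xi^{T}|\le L\,[1+H(\xi)],\\[6pt]
\ \displaystyle \nu(M)\int_{\R^n}H(D\psi)\,dx\le\int_{\R^n}[F(A+D\psi)-F(A)]\,dx .
\end{cases}
\end{equation}
The first inequality is required for every $\xi$. The second is required for every $M>0$, with some $\nu(M)>0$, whenever $|A|\le M$ and $\psi\in W^{1,H}(\R^n)$ has compact support. These conditions hold for the natural polyconvex examples.

\begin{proposition}\label{poly}
Let $F(\xi)=G(\Lambda_1\xi,\dots,\Lambda_k\xi)$, where $G$ is smooth and the eigenvalues of its Hessian lie between two positive constants. Then $F$ satisfies \eqref{assF}. In particular, so does $F=H$.
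\end{proposition}

\begin{definition}
A map $u\in W^{1,H}_{\rm loc}(\Omega)$ with values in $\N$ is a local minimizer of $\mathcal F$ if $\mathcal F(u,U)\le\mathcal F(v,U)$ for every open set $U\Subset\Omega$ and every $\N$-valued $v\in W^{1,H}_{\rm loc}(\Omega)$ that agrees with $u$ outside $U$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{assF} and that
\begin{equation}\label{range}
\text{either}\quad k=2\ \text{ and $n$ is arbitrary,}\qquad\text{or}\quad n\le4\ \text{ and $k$ is arbitrary.}
\end{equation}
Let $u$ be a local minimizer of $\mathcal F$. Then there is an open set $\Omega_u\subset\Omega$ such that
\[
u\in C^\infty(\Omega_u,\N)\qquad\text{and}\qquad|\Omega\setminus\Omega_u|=0 .
\]
A point $x_0$ belongs to $\Omega_u$ if and only if
\begin{equation}\label{regpoint}
\limsup_{r\to0}|(Du)_{B_r(x_0)}|<\infty\qquad\text{and}\qquad
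\liminf_{r\to0}\mint_{B_r(x_0)}H\big(Du-(Du)_{B_r(x_0)}\big)\,dx=0 .
\end{equation}
\end{theorem}

Thus local minimizers of \eqref{skyrme} are partially regular in every dimension, with no condition on the topology of $\N$. The second alternative in \eqref{range} covers, for instance,
\[
\int_\Omega\left(|Dw|^2+|\Lambda_2Dw|^2+|\operatorname{cof}Dw|^2+(\det Dw)^2\right)dx,\qquad w\colon\Omega\subset\R^4\to\R^4 .
\]
To our knowledge Theorem \ref{main} is new for every $n\ge4$, even without a constraint. Lower dimensions are included because they need no separate argument. The case $n\ge5$, $k\ge3$ is left open, and we do not estimate the Hausdorff dimension of the singular set. For $n\ge5$ this set can be non-empty.

\begin{proposition}\label{sing}
Let $n\ge5$, $k=2$ and $x'=(x_1,\dots,x_5)$. The map $u_0(x)=x'/|x'|$ is a local minimizer of \eqref{skyrme} among maps from $\R^n$ to $\Sp^4$.
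\end{proposition}

\subsection{An extension theorem in the critical dimension}

The difficulty in Theorem \ref{main} is the construction of competitors. Multiplying a map $w$ by a cut-off function $\eta$ creates terms of size $|w|^2|D\eta|^2|Dw|^2$. These are not controlled by the energy when $w$ is large on a thin set. Homogeneous extension from the boundary of a $d$-dimensional cell has no such defect, but it controls $|\Lambda_2Dw|^2$ only for $d\ge5$. A cell by cell construction in dimension $n\ge4$ must fill four-dimensional cells, where both devices fail. The next theorem fills them.

\begin{theorem}\label{ext}
Let $d\ge2$ satisfy $d\le4$ or $d>2k$. Let $f\in W^{1,H}(\Sp^{d-1})$ take its values in a closed set $Y\subset\R^N$, and assume that
\[
E:=\int_{\Sp^{d-1}}H(Df)\le1 .
\]
Then $f$ is the trace of a map $v\in W^{1,H}(B^d)$ such that
\[
\int_{B^d}H(Dv)\,dx\le cE\qquad\text{and}\qquad\dist(v,Y)\le cE^{1/4}\quad\text{a.e.},
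\]
where $B^d$ is the unit ball of $\R^d$ and $c\equiv c(d,N,k)$.
\end{theorem}

No bound on the oscillation of $f$ is assumed. When $Y=\N$ and $E$ is small, the second estimate allows us to project $v$ onto $\N$, so the theorem also produces manifold valued extensions.

\subsection{Overview of the paper}

Sections \ref{notation} and \ref{basic} contain notation and elementary constructions. In Section \ref{collapsesec} we show that a surface of area $a$ in $\R^N$ can be sent to a surface of zero area by a $1$-Lipschitz map that moves points by at most $c\sqrt a$. Related collapsing results, for sets of small Lebesgue measure, are due to Alberti, Cs\"ornyei \& Preiss \cite{ACP} in the plane. Contractions with small displacement in every dimension appear in G\'asp\'ar's solution of Laczkovich's problem \cite{Ga}. We give a direct proof of the statement we need. It combines three known devices: the transport proof of the isoperimetric inequality \cite[Chapter 6]{Vi}, projection onto a coordinate plane as in \cite{DP}, and a penalization of the kind used in \cite{AKi}.

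Section \ref{extsec} proves Theorem \ref{ext}, and its main part is the case $d=4$. We collapse the area carried by the faces of a grid. The map then splits into a part of rank one, which can be extended homogeneously, and isolated pieces supported in smaller cubes. The energy grows by a factor independent of the mesh, so on a fine enough grid the procedure can be repeated indefinitely at a summable cost.

In Section \ref{mainsec} we derive an interpolation lemma modelled on that of Luckhaus \cite{Lu}. It yields a Caccioppoli inequality in terms of $H$, and Theorem \ref{main} follows by the blow-up method of \cite{Ev}. Section \ref{singsec} proves Proposition \ref{sing}.

\section{Notation}\label{notation}

The letter $c$ stands for a constant that may change at each occurrence. Unless otherwise stated, it depends only on the dimensions and on $k$. We write $(g)_U=\mint_Ug$ for the average of $g$ over $U$. If $Q$ is a cube, $\lambda Q$ is the concentric cube whose side is $\lambda$ times that of $Q$. Matrices carry the Euclidean norm. On a sphere, or on the boundary of a cube, $D$ is the tangential derivative and integrals are taken with respect to surface measure.

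We shall use two algebraic inequalities. If $|S|,|R|,|\zeta|\le M$, then
\begin{equation}\label{alg}
H(S\xi R)\le c(M)H(\xi),\qquad H(\xi+\zeta)\le c(M)\left[H(\xi)+|\zeta|^2\right].
\end{equation}
The first follows from $\Lambda_j(S\xi R)=\Lambda_jS\,\Lambda_j\xi\,\Lambda_jR$, and holds with constant one when $S$ and $R$ have operator norm at most one. For the second, note that a minor of $\xi+\zeta$ is a sum of products of a minor of $\xi$ and a minor of $\zeta$, at least one of which has positive order. By \eqref{alg}, bi-Lipschitz changes of variables preserve $W^{1,H}$ and alter the energy by a bounded factor. In this way we pass between balls and cubes.

We say that a map $w$ \emph{has rank one} if $\Lambda_2Dw=0$ a.e.; in that case $H(Dw)=|Dw|^2$.

If $\Phi\colon\R^N\to\R^N$ is $1$-Lipschitz, then at almost every point $|D(\Phi\circ w)\zeta|\le|Dw\,\zeta|$ for all vectors $\zeta$. Hence
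\begin{equation}\label{chain}
D(\Phi\circ w)(x)=S(x)Dw(x)\qquad\text{and}\qquad H(D(\Phi\circ w))\le H(Dw)\quad\text{a.e.},
\end{equation}
where $S(x)$ has operator norm at most one.

We fix a smooth map $\Pi\colon\R^N\to\R^N$, with bounded first and second derivatives, that agrees with the nearest point projection onto $\N$ in a uniform neighbourhood of $\N$. For $y\in\N$, the matrix $D\Pi(y)$ is the orthogonal projection onto $T_y\N$. When $\N=\R^N$ we take $\Pi=\id$.

\section{Basic material}\label{basic}

\subsection{Slicing and elementary extensions}\label{slicing}

Let $w\in W^{1,2}(U,\R^N)$, with $U\subset\R^m$ open, and fix Borel representatives of $w$ and $Dw$. Let $K$ be a finite cubical complex. For almost every $a$ such that $a+K\subset U$, the following holds for each cell $\sigma$ of $a+K$: the restriction $w|_\sigma$ belongs to $W^{1,2}(\sigma)$, its derivative is the restriction of $Dw$, and its traces on the facets of $\sigma$ are the restrictions of $w$. Indeed, take smooth maps $w_i$ with $\sum_i\|w_i-w\|^2_{W^{1,2}}<\infty$. By Fubini's theorem, for almost every $a$ we have $(w_i,Dw_i)\to(w,Dw)$ in $L^2$ of every cell. Such translations will be called \emph{generic}.

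Next, let $d\ge3$ and $f\in W^{1,H}(\Sp^{d-1})$. The \emph{homogeneous extension} $v(x)=f(x/|x|)$ belongs to $W^{1,2}(B^d)$, and polar coordinates give
\begin{equation}\label{hom}
\int_{B^d}|\Lambda_jDv|^2\,dx=\frac1{d-2j}\int_{\Sp^{d-1}}|\Lambda_jDf|^2\qquad\text{if }2j<d .
\end{equation}
If $f$ has rank one, so does $v$. Therefore $\int H(Dv)\le\int H(Df)$ whenever $d>2k$ or $f$ has rank one.

\begin{lemma}\label{linear}
Let $U$ be a cube or a sphere, $f\in W^{1,H}(U)$ and $T>0$. Let $g=\Phi\circ f$, where $\Phi$ is $1$-Lipschitz, and assume that $|g-f|\le MT$. Then $v(x,t):=f(x)+(t/T)(g(x)-f(x))$ satisfies
\[
\int_{U\times(0,T)}H(Dv)\le c(M)\left(T\int_UH(Df)+\frac1T\int_U|g-f|^2\right).
\]
\end{lemma}

\begin{proof}
By \eqref{chain}, $D_xv=S(x,t)Df$ with $S$ bounded. Moreover $|\partial_tv|=|g-f|/T\le M$. Now apply \eqref{alg}.
\end{proof}

The following is a version of the opening construction of Brezis \& Li \cite{BL}.

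\begin{lemma}\label{opening}
Let $m\in\{2,3\}$, let $C\subset\Sp^m$ be an open spherical cap, and let $f\in W^{1,H}(\Sp^m)$ take its values in a closed set $Y$. There are a rotation $O$ and a $Y$-valued map $v\in W^{1,H}(\Sp^m\times(0,1))$ with the following properties. The trace of $v$ at $t=0$ is $f$. Its trace $f_1$ at $t=1$ belongs to $W^{1,H}(\Sp^m)$ and is constant outside $OC$. Moreover,
\[
\int_{\Sp^m\times(0,1)}H(Dv)+\int_{\Sp^m}H(Df_1)\le c(C)\int_{\Sp^m}H(Df).
\]
If $f$ has rank one, so do $v$ and $f_1$.
\end{lemma}

\begin{proof}
Choose a Lipschitz map $\psi\colon\Sp^m\times[0,1]\to\Sp^m$ such that $\psi(\cdot,0)=\id$ and $\psi(\cdot,1)$ is constant outside $C$. For instance, multiply the geodesic distance from the centre of $C$ by $1+\lambda t$, with $\lambda$ large, and truncate at $\pi$. For every Borel function $h\ge0$ and every $(\omega,t)$, the average of $h(O\psi(\omega,t))$ over all rotations $O$ equals $(h)_{\Sp^m}$.

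Apply this to $h=\sum_i(|f_i-f|^2+|Df_i-Df|^2)$, where the smooth maps $f_i$ converge rapidly to $f$ in $W^{1,2}$. For almost every $O$ we obtain $f_i\circ O\psi\to f\circ O\psi$ in $W^{1,2}$, both on the cylinder and on its two ends. The chain rule and the traces therefore pass to the limit. Taking $h=H(Df)$ and using \eqref{alg}, we can select $O$ so that the energy bound also holds. The required map is $v(\omega,t):=f(O\psi(O^{-1}\omega,t))$. The last assertion follows from the chain rule.
\end{proof}

\begin{lemma}\label{rankone}
Let $R\subset\R^3$ be a cube of side $s$. Let $g\in W^{1,2}(\partial R,\R^N)$ have rank one and values in a closed set $Y$. There is a $Y$-valued map $\tilde g\in W^{1,2}(2R\setminus\overline R,\R^N)$ of rank one, with trace $g$ on $\partial R$ and constant trace on $\partial(2R)$, such that
\[
\int_{2R\setminus R}|D\tilde g|^2\,dx\le cs\int_{\partial R}|Dg|^2 .
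\]
\end{lemma}

\begin{proof}
After scaling and a bi-Lipschitz change of variables, we may work on $\Sp^2\times(0,2)$. On $\Sp^2\times(0,1)$ we use Lemma \ref{opening}, with $C$ a hemisphere. At $t=1$ we reach a map $g_1$ of rank one that equals a constant $b\in Y$ outside $OC$. We set $\tilde g=b$ on $(\Sp^2\setminus OC)\times(1,2)$. The remaining set $OC\times(1,2)$ is bi-Lipschitz equivalent to $B^3$. Its boundary carries the rank one map given by $g_1$ on the bottom and by $b$ elsewhere. We fill it by homogeneous extension.
\end{proof}

\subsection{Polyconvex integrands}

\begin{proof}[Proof of Proposition \ref{poly}]
Write $\mathbf M(\xi)=(\Lambda_1\xi,\dots,\Lambda_k\xi)$, so that $H=|\mathbf M|^2$. We have
\[
|\partial\mathbf M(\xi)\zeta|\le c(1+|\mathbf M(\xi)|)|\zeta|,\qquad|\partial\mathbf M(\xi)(S\xi)|\le c|S||\mathbf M(\xi)|
\]
for all $\zeta\in\R^{N\times n}$ and $S\in\R^{N\times N}$. Since $DG$ grows at most linearly, \eqref{assF}$_1$ follows.

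Expanding the minors gives $\mathbf M(A+z)-\mathbf M(A)=T_A\mathbf M(z)$. Here $T_A$ is linear, depends polynomially on $A$, and is block triangular with identity blocks on the diagonal. For $|A|\le M$, the uniform convexity of $G$ thus yields
\[
F(A+z)-F(A)\ge DG(\mathbf M(A))\cdot T_A\mathbf M(z)+\nu(M)H(z).
\]
It remains to check that $\int\mathbf M(D\psi)\,dx=0$ for compactly supported $\psi\in W^{1,H}(\R^n)$. If $\omega$ is a closed $L^2$ form, then $d\psi^i\wedge\omega=d(\psi^i\omega)$ in distributions, as one sees by smoothing $\psi^i$. By induction on $j\le k$, each form $d\psi^{i_1}\wedge\dots\wedge d\psi^{i_j}$ is a closed $L^2$ form with a compactly supported primitive. Its coefficients therefore have zero integral.
\end{proof}

\subsection{The linearized Euler--Lagrange equation}

In this subsection $|A|\le M$, and constants also depend on $M$, $F$ and $\N$. We set
\[
F_A(z):=F(A+z)-F(A)-\partial F(A)\cdot z .
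\]
Using Taylor's formula for $|z|\le1$, and \eqref{assF}$_1$ with \eqref{alg} for $|z|>1$, we find
\begin{equation}\label{taylor}
|F_A(z)|+|\partial F(A+z)-\partial F(A)-\partial^2F(A)z|\le cH(z).
\end{equation}
Replacing $\psi$ by $t\psi$ in \eqref{assF}$_2$ and letting $t\to0$ shows that $\partial^2F(A)$ satisfies the Legendre--Hadamard condition with constant $2\nu(M)$.

\begin{lemma}\label{EL}
Let $u$ be a local minimizer and $B_r\Subset\Omega$. Assume that $r\le1$ and $\E:=\mint_{B_r}H(Du-A)\,dx\le1$. Let $y_0\in\N$ be a point nearest to $(u)_{B_r}$, and let $P_0:=D\Pi(y_0)$. Then
\begin{equation}\label{tangent}
\mint_{B_r}|u-y_0|^2\,dx\le cr^2,\qquad\mint_{B_r}|(I-P_0)Du|\,dx\le cr .
\end{equation}
Moreover, every $\varphi\in C_c^\infty(B_r,\R^N)$ with $P_0\varphi=\varphi$ satisfies
\begin{equation}\label{approx}
\left|\mint_{B_r}\partial^2F(A)(Du-A)\cdot D\varphi\,dx\right|\le c(\E+r)\|D\varphi\|_\infty .
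\end{equation}
\end{lemma}

\begin{proof}
We have $|u-y_0|\le2|u-(u)_{B_r}|$ a.e., so Poincar\'e's inequality gives the first estimate in \eqref{tangent}. Since $Du=D\Pi(u)Du$, we have $|(I-P_0)Du|\le c|u-y_0||Du|$, and the second follows.

To derive the equation under non-standard growth we differentiate along projected variations by dominated convergence, as in \cite[Section 3.2]{DM}. For small $|t|$, the map $u_t:=\Pi(u+t\varphi)$ is $\N$-valued and
\[
Du_t=S_tDu+tD\Pi(u+t\varphi)D\varphi,\qquad S_t:=I+D\Pi(u+t\varphi)-D\Pi(u).
\]
By \eqref{alg}, $H(Du_t)\le c_\varphi[1+H(Du)]$. The matrices $S_t$ are uniformly invertible, so
\[
\partial_tDu_t=(\partial_tS_t)S_t^{-1}Du_t+\zeta_t
\]
with $\zeta_t$ uniformly bounded. Hence \eqref{assF}$_1$ gives $|\partial_tF(Du_t)|\le c_\varphi[1+H(Du)]$, and we may differentiate under the integral sign. Minimality and $|\partial_tS_t|\le c|\varphi|$ then yield
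\[
\left|\int_{B_r}\partial F(Du)\cdot D\Pi(u)D\varphi\,dx\right|\le c\int_{B_r}|\varphi|\,[1+H(Du)]\,dx .
\]
Now $|\varphi|\le r\|D\varphi\|_\infty$ and $|D\Pi(u)D\varphi-D\varphi|\le c\min\{1,|u-y_0|\}|D\varphi|$. Therefore
\begin{align*}
\left|\mint_{B_r}\partial F(Du)\cdot D\varphi\,dx\right|
&\le c\|D\varphi\|_\infty\mint_{B_r}\big(r+\min\{1,|u-y_0|\}\big)[1+H(Du-A)]\,dx\\
&\le c(r+\E)\|D\varphi\|_\infty .
\end{align*}
Since $\int\partial F(A)\cdot D\varphi\,dx=0$, estimate \eqref{approx} follows from \eqref{taylor}.
\end{proof}

\section{Collapsing area by contractions}\label{collapsesec}

In this section $\Sigma$ is either $\Sp^2$ or a finite disjoint union of open squares. For $g\in W^{1,2}(\Sigma,\R^N)$ we consider the area, counted with multiplicity,
\[
\A(g):=\int_\Sigma|\Lambda_2Dg|\le\frac12\int_\Sigma|Dg|^2 .
\]

\begin{lemma}[Collapsing lemma]\label{collapse}
For every $g\in W^{1,2}(\Sigma,\R^N)$ there is a $1$-Lipschitz map $\Phi\colon\R^N\to\R^N$ such that $\Phi\circ g$ has rank one and
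\[
\|\Phi-\id\|_\infty\le c(N)\,\A(g)^{1/2}.
\]
\end{lemma}

We use the following form of the theorems of Brenier \cite{Br} and McCann \cite{Mc}; see also \cite[Theorems 2.12 and 4.8]{Vi}. \emph{If $Z\subset\R^2$ is bounded and measurable, with $|Z|=\pi\rho^2>0$, there is a convex function $\phi_0\colon\R^2\to\R$ with $|\nabla\phi_0|\le\rho$ whose Alexandrov Hessian has determinant one a.e.\ in $Z$.} By the arithmetic-geometric mean inequality, and since the singular part of the Hessian is non-negative,
\begin{equation}\label{lapl}
\Delta\phi_0\ge2\chi_Z\qquad\text{in distributions.}
\end{equation}

\begin{proof}
Set $\gamma:=\binom N2^{-1/2}$.

\smallskip
\noindent\emph{Step 1: An infinitesimal contraction.}
Assume that $a:=\A(g)>0$. We claim that, for all small $t>0$, there is a $1$-Lipschitz map $\Phi_t$ with
\begin{equation}\label{inf}
\|\Phi_t-\id\|_\infty\le ta^{1/2},\qquad\A(\Phi_t\circ g)\le(1-\gamma^5t)\,a+O(t^2).
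\end{equation}
Let $J:=|\Lambda_2Dg|$. Where $J>0$, let $\tau$ be the unit $2$-vector spanning the image of $Dg$. At each such point some component of $\tau$ has modulus at least $\gamma$. Hence there are indices $i<j$ and a measurable set $V\subset\{J>0\}$ such that
\[
|\tau_{ij}|\ge\gamma\ \text{ on }V,\qquad\int_VJ\ge\gamma^2a .
\]
After removing a null set, $V$ is a countable union of measurable sets on which $g$ is Lipschitz, so the area formula holds on $V$; see \cite[3.1.8, 3.2.5]{Fe}. Let $p(y):=(y_i,y_j)$, and let $\Theta(z)$ be the number of points $x\in V$ with $p(g(x))=z$. Then
\[
\gamma^3a\le\int_{\R^2}\Theta\,dz=\int_V|\tau_{ij}|J\le a .
\]
Choose a bounded measurable set $Z\subset\{\Theta>0\}$ with $\int_Z\Theta\ge\frac34\int\Theta$. Since $\Theta$ is integer valued, $|Z|\le a$. Let $\phi$ be a mollification of the function $\phi_0$ associated with $Z$. It is smooth and convex, its Hessian is bounded, and $|\nabla\phi|\le a^{1/2}$. By \eqref{lapl} and dominated convergence, if the mollification radius is small then
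\[
\int_{\R^2}\Theta\,\Delta\phi\,dz\ge\int_{\R^2}\Theta\,dz\ge\gamma^3a .
\]

Put $\psi:=\phi\circ p$ and $\Phi_t:=\id-t\nabla\psi$. For small $t$ we have $0\le D\Phi_t\le I$, so $\Phi_t$ is $1$-Lipschitz. The first variation of the area reads
\[
\A(\Phi_t\circ g)=a-t\int_{\{J>0\}}\tr_\tau D^2\psi(g)\,J+O(t^2),
\]
where $\tr_\tau$ denotes the trace on the plane $\tau$. The integrand is non-negative. On $V$, the two singular values of $p|_\tau$ are at most one and have product $|\tau_{ij}|$, so both are at least $\gamma$. Consequently
\[
\int_V\tr_\tau D^2\psi(g)\,J\ge\gamma^2\int_V\Delta\phi(p(g))\,|\tau_{ij}|J=\gamma^2\int_{\R^2}\Theta\,\Delta\phi\,dz\ge\gamma^5a ,
\]
and \eqref{inf} follows.

\smallskip
\noindent\emph{Step 2: Penalization.}
On the set of $1$-Lipschitz maps of $\R^N$ into itself, consider
\[
\mathcal I(\Phi):=\A(\Phi\circ g)^{1/2}+\frac{\gamma^5}4\|\Phi-\id\|_\infty .
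\]
A minimizing sequence $\Phi_m$ has a subsequence converging locally uniformly to a $1$-Lipschitz map $\Phi$. Along it, $\Phi_m\circ g\rightharpoonup\Phi\circ g$ in $W^{1,2}$. The $2\times2$ minors then converge in distributions, so $\A$ is lower semicontinuous along the subsequence. Thus $\Phi$ minimizes $\mathcal I$.

Suppose that $a:=\A(\Phi\circ g)>0$. Step 1, applied to $\Phi\circ g$, gives
\[
\mathcal I(\Phi_t\circ\Phi)\le\mathcal I(\Phi)-\frac{\gamma^5}4\,ta^{1/2}+O(t^2),
\]
which contradicts minimality. Hence $\Phi\circ g$ has rank one. The displacement bound follows from $\mathcal I(\Phi)\le\mathcal I(\id)$.
\end{proof}

\section{Proof of Theorem \ref{ext}}\label{extsec}

\subsection{The non-critical dimensions}

If $d>2k$, we take the homogeneous extension and use \eqref{hom}.

If $d=2$, then $f$ is continuous and $|f-b|\le cE^{1/2}$ for any one of its values $b$. We take $v(x):=b+|x|(f(x/|x|)-b)$. In the polar frame the columns of $Dv$ are $f-b$ and $Df$, so the assertion follows from \eqref{alg}.

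If $d=3$, Lemma \ref{collapse} provides a map $g=\Phi\circ f$ of rank one with $|g-f|\le cE^{1/2}$. On the shell $\{1/2<|x|<1\}$ we pass from $f$ to $g$ by Lemma \ref{linear}. On the inner ball we extend $g$ homogeneously. Both parts have energy at most $cE$ and stay within distance $cE^{1/2}\le cE^{1/4}$ of $Y$.

\subsection{One stage of the construction in dimension four}

A \emph{box with data} is a triple $(P,f,b)$ of the following kind. The set $P=Q\times(t_0,t_0+T)$ is the product of an open cube $Q\subset\R^3$ and an interval, $b\in\R^N$, and $f\in W^{1,H}(Q)$ equals $b$ outside $\frac12Q$. Its \emph{boundary values} are $f$ on the bottom $Q\times\{t_0\}$ and $b$ on the rest of $\partial P$. Its \emph{energy} is $\int_QH(Df)\,dx$.

The next lemma fills such a box, except for finitely many smaller boxes of the same kind. The essential point is that $c_0$ does not depend on the mesh $\delta$.

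\begin{lemma}\label{stage}
There is $c_0\equiv c_0(N,k)\ge1$ with the following property. Let $\delta,\theta\in(0,1/8]$. Let $(P,f,b)$ be a box with data, where $P=Q\times(0,T)$, the cube $Q$ has side $\ell$, the energy is $E$, and $f$ takes its values in a closed set $Y$. Assume that
\begin{equation}\label{tall}
T\ge4\ell\qquad\text{and}\qquad T\ge h:=\delta^{-1/2}(\ell E)^{1/4}.
\end{equation}
Then there are finitely many boxes with data $(P_i,f_i,b_i)$, where
\[
P_i=Q_i\times(T/2,T/2+\theta T)
\]
and the cubes $Q_i\Subset Q$ have side $\delta\ell/2$ and disjoint closures, and there is a map $v\in W^{1,H}(P\setminus\bigcup_i\overline{P_i})$, such that:
\begin{itemize}
\item[(a)] the traces of $v$ on $\partial P$ and on each $\partial P_i$ are the respective boundary values;
\item[(b)] $\sum_i\int_{Q_i}H(Df_i)\,dx\le c_0E$ and $\int H(Dv)\,dx\,dt\le c_0TE$;
\item[(c)] the values of $v$ and of all the $f_i$ lie within distance $c_0h$ of $Y$.
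\end{itemize}
\end{lemma}

\begin{proof}
All constants below are independent of $\delta$ and $\theta$.

\smallskip
\noindent\emph{Step 1: Collapsing a skeleton, for $0<t<T/4$.}
Let $s:=\delta\ell$. Let $R_i$ be those cubes of a generic translate of the grid $s\mathbb Z^3$ that meet $\frac12Q$. They are compactly contained in $Q$. By averaging over translations, we can arrange that
\begin{equation}\label{faces}
s\sum_i\int_{\partial R_i}H(Df)\le cE .
\end{equation}
Let $\Sigma$ be the disjoint union of the faces of the $R_i$. Its total area is at most $c\ell^2/\delta$. By the Cauchy--Schwarz inequality and \eqref{faces},
\[
\A(f|_\Sigma)\le c\left(\frac{\ell^2}\delta\cdot\frac E{\delta\ell}\right)^{1/2}=ch^2 .
\]
Lemma \ref{collapse} gives a $1$-Lipschitz map $\Phi$ such that $\Phi\circ f|_\Sigma$ has rank one and $\|\Phi-\id\|_\infty\le ch$. Adding a constant to $\Phi$ at most doubles its displacement if we normalize $\Phi(b)=b$, and we do so.

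The map $g:=\Phi\circ f$ equals $b$ outside $\frac12Q$. It takes its values in the closed $ch$-neighbourhood $Y'$ of $Y$. We have $|g-f|\le ch\le cT$, and also $|g-f|\le2|f-b|$. By Poincar\'e's inequality,
\[
\int_Q|g-f|^2\,dx\le c\ell^2E\le cT^2E .
\]
On $Q\times(0,T/4)$ we let $v$ be the affine homotopy from $f$ to $g$. By Lemma \ref{linear}, its energy is at most $cTE$.

\smallskip
\noindent\emph{Step 2: Isolating the cells, for $T/4<t<T/2$.}
The trace of $g$ on $\partial R_i$ has rank one. By Lemma \ref{rankone}, $g|_{R_i}$ extends to a map $g_i\in W^{1,2}_{\rm loc}(\R^3,\R^N)$ with values in $Y'$, which has rank one outside $R_i$ and equals a constant $b_i$ outside $2R_i$. By \eqref{chain} and \eqref{faces},
\begin{equation}\label{gi}
\sum_i\int_{\R^3}H(Dg_i)\,dx\le cE .
\end{equation}

We now fold $g_i$ into $R_i$ without changing it on $\partial R_i$. Let $x_i$ be the centre of $R_i$, and put $r_i(x):=2|x-x_i|_\infty/s$, so that $R_i=\{r_i<1\}$. For $x\in\overline{R_i}$ and $\sigma\in[0,1]$ define
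\[
\Psi_i(x,\sigma):=x_i+\frac{\rho_\sigma(r_i(x))}{r_i(x)}(x-x_i),\qquad\rho_\sigma(r):=\min\{(1+7\sigma)r,\ 7-6r\},
\]
with $\Psi_i(x_i,\sigma):=x_i$. Then $\Psi_i(x,\sigma)=x$ if $\sigma=0$ or $x\in\partial R_i$. On $\{r_i\le1/(1+\sigma)\}$, the map $\Psi_i(\cdot,\sigma)$ is a dilation by a factor between $1$ and $8$. On the rest of $R_i$ it is the restriction of a fixed bi-Lipschitz map of $\{1/2\le r_i\le1\}$ onto $\{1\le r_i\le4\}$. Hence $|D_x\Psi_i|\le c$, $|\partial_\sigma\Psi_i|\le cs$, and
\begin{equation}\label{compress}
\int_{R_i}\eta(\Psi_i(x,\sigma))\,dx\le c\int_{4R_i}\eta\,dx\qquad\text{for every Borel function }\eta\ge0 .
\end{equation}
For $T/4<t<T/2$ we set
\[
v(x,t):=g_i\big(\Psi_i(x,4t/T-1)\big)\ \text{ if }x\in R_i,\qquad v(x,t):=b\ \text{ if }x\notin\textstyle\bigcup_i\overline{R_i}.
\]
Approximating $g_i$ by smooth maps and using \eqref{compress}, we see that $v$ is a $W^{1,2}$ map on each $R_i\times(T/4,T/2)$ and that the chain rule holds. Its trace on the bottom and on the lateral boundary is $g$. The pieces therefore fit together, and they fit with Step 1. Since $s\le T$, the estimates \eqref{alg}, \eqref{gi} and \eqref{compress} bound the energy of this layer by $cTE$.

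The trace $g^*$ at $t=T/2$ equals $g_i\circ\Psi_i(\cdot,1)$ on $R_i$. It belongs to $W^{1,H}(Q)$ and has energy at most $cE$.

\smallskip
\noindent\emph{Step 3: The new boxes, for $T/2<t<3T/4$.}
Let $Q_i:=\frac12R_i$ and $f_i:=g^*|_{Q_i}$. Then $f_i(x)=g_i(x_i+8(x-x_i))$, which equals $b_i$ outside $\frac14R_i=\frac12Q_i$. Thus $(P_i,f_i,b_i)$ is a box with data, and the sum of the energies of these boxes is at most $cE$.

Define $g^{**}$ to be $b_i$ on each $Q_i$ and $g^*$ elsewhere. It belongs to $W^{1,2}(Q,\R^N)$, equals $b$ near $\partial Q$, and has energy at most $cE$. Moreover it has rank one, because $\Psi_i(\cdot,1)$ maps $R_i\setminus Q_i$ into the complement of $R_i$. We set
\[
v(x,t):=g^{**}(x)\qquad\text{on }\ \big(Q\times(T/2,3T/4)\big)\setminus\textstyle\bigcup_i\overline{P_i}.
\]
This matches Step 2, gives the required traces on each $\partial P_i$, and has energy at most $cTE$.

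\smallskip
\noindent\emph{Step 4: Closing the box, for $3T/4<t<T$.}
Since $\ell\le T/4$, the four-dimensional cube $Q\times(3T/4,3T/4+\ell)$ lies in $P$. On its boundary we prescribe $g^{**}$ on the bottom and $b$ elsewhere. This boundary map has rank one, so its homogeneous extension has energy at most $c\ell E$. We take that extension as $v$, and set $v=b$ in the remaining part of $P$.

Properties (a) and (b) now follow. All values used lie in $Y'$, which gives (c).
\end{proof}

\subsection{Iteration and conclusion}

We fix
\[
\theta:=\frac1{8c_0},\qquad\delta:=\frac{\theta^4}{c_0}.
\]

\begin{lemma}\label{box}
With this choice of $\delta$, let $(P,f,b)$ satisfy the assumptions of Lemma \ref{stage}. Then its boundary values have an extension $v\in W^{1,H}(P)$ such that
\[
\int_PH(Dv)\,dx\,dt\le2c_0TE,\qquad\dist(v,Y)\le2c_0h\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
Each box produced by Lemma \ref{stage} has height $\theta T$, side $\delta\ell/2\le\theta\ell$, and energy at most $c_0E$. The quantity $h$ associated with it is at most $(\delta c_0)^{1/4}h=\theta h$. Hence it satisfies \eqref{tall}, and Lemma \ref{stage} can be applied to it in turn.

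Continuing in this way we obtain a finite family of boxes in each generation $j\ge0$, where $P$ is the only box of generation zero. The boxes of generation $j$ have height $\theta^jT$ and total energy at most $c_0^jE$, and their quantities $h$ are at most $\theta^jh$. Their union $U_j$ decreases with $j$, and $|U_j|\le\theta^j|P|$. The successive applications of the lemma therefore define a map $v$ almost everywhere in $P$. It is a Sobolev map on each $P\setminus\overline{U_j}$, and
\[
\sum_{j\ge0}\int_{U_j\setminus U_{j+1}}H(Dv)\le c_0TE\sum_{j\ge0}(\theta c_0)^j\le2c_0TE,\qquad
\dist(v,Y)\le c_0h\sum_{j\ge0}\theta^j\le2c_0h .
\]

It remains to show that $v\in W^{1,2}(P,\R^N)$. Let $v_j$ equal $v$ outside $U_j$. In each box of generation $j$, define $v_j$ by homogeneous extension in the lowest four-dimensional cube, and as the constant attached to that box above it. By \eqref{hom} for minors of order one,
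\[
\int_{U_j}|Dv_j|^2\le c\,(\theta c_0)^jTE .
\]
Thus the maps $v_j$ are bounded in $W^{1,2}(P,\R^N)$, and they all have the prescribed trace. They converge to $v$ almost everywhere, hence weakly in $W^{1,2}$. So $v\in W^{1,2}(P,\R^N)$ has the prescribed trace. Since $|\bigcap_j\overline{U_j}|=0$, the sum above is the energy of $v$ on $P$.
\end{proof}

We can now prove Theorem \ref{ext} for $d=4$. Identify $\Sp^3$ with the boundary of $(-1,1)^4$ by radial projection. Let $Q=(-1,1)^3$, and fix a cap $C$ whose image lies in $\frac12Q\times\{-1\}$. We apply Lemma \ref{opening} in the shell $\{1/2<|x|<1\}$. After a rotation and a bi-Lipschitz change of variables, it remains to fill the cube $(-1,1)^4$ with the boundary values of a box with data. The energy of this box is at most $c_1E\le c_1$, where $c_1\equiv c_1(N,k)$.

Stretch the last variable so that the height becomes
\[
T:=\max\{8,\ \delta^{-1/2}(2c_1)^{1/4}\}.
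\]
This leaves the data unchanged and ensures \eqref{tall}. Lemma \ref{box} gives an extension with energy at most $cE$ and values within distance $cE^{1/4}$ of $Y$. Since $T$ depends only on $N$ and $k$, undoing the changes of variables completes the proof. \qed

\section{Proof of Theorem \ref{main}}\label{mainsec}

We assume \eqref{assF} and \eqref{range}, and set $\kappa:=4\sqrt n$. The proof has five steps. The first two turn Theorem \ref{ext} into a Caccioppoli inequality, the third proves decay of the excess, and the last two give regularity on an open set of full measure. In this section $\delta$ denotes the reciprocal of a positive integer.

\medskip
\noindent\emph{Step 1: Interpolation in a thin layer.}

\begin{lemma}\label{glue}
There is $\eps_0\equiv\eps_0(n,N,k)>0$ with the following property. Let $w\in W^{1,H}(B_{\kappa r})$ take its values in a closed set $Y$, and assume that
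\[
X:=\mint_{B_{\kappa r}}\left(H(Dw)+\frac{|w|^2}{\delta^2r^2}\right)dx\le\eps_0\delta^{n-1}.
\]
Then there are a cube $Q$ with $B_r\subset Q\Subset B_{\kappa r}$ and maps $w_-\in W^{1,H}(Q)$, $w_+\in W^{1,H}(\R^n\setminus\overline Q)$, both having the same trace as $w$ on $\partial Q$, such that $w_-=0$ on $\frac12Q$, the support of $w_+$ is bounded, and
\[
\int_QH(Dw_-)\,dx+\int_{\R^n\setminus Q}H(Dw_+)\,dx\le c\,\delta r^nX,\qquad\dist(w_-,Y)\le cr .
\]
The constant $c$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Replacing $w$ by $w(x_0+r\,\cdot)/r$, where $x_0$ is the centre of the ball, we may assume that $r=1$ and $x_0=0$. Divide the boundary of $(-2,2)^n$ into cubes of side $\delta$. The resulting complex has at most $c\delta^{1-n}$ cells. Averaging over $a\in(-1/2,1/2)^n$, we find a generic translate $K$ of this complex, subdividing the boundary of $Q:=a+(-2,2)^n$, such that
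\[
\sum_{\sigma\in K}\mint_\sigma\left(H(Dw)+\frac{|w|^2}{\delta^2}\right)\le\eta:=c\,\delta^{1-n}X\le c\,\eps_0 .
\]
The sum runs over cells of all dimensions, and an average over a vertex is the value there.

We define a map $z$ on $\partial Q\times[0,\delta]$, equal to $w$ on the bottom and to $0$ on the top. We proceed by induction on the dimension $d$ of the cells $\sigma\times[0,\delta]$, and write $e_d$ for the sum of the averages of $H(Dz)$ over these cells. For $d=1$ we interpolate linearly, so that $e_1\le\eta$. If $\eta\le1$, then $|w|\le\delta$ at the vertices. All values used so far, including $0$, then lie within distance $\delta$ of $Y$.

Let $2\le d\le n$. The map $z$ is already defined on the boundary of each $d$-dimensional cell. It belongs to $W^{1,H}$ there, because the traces on adjacent facets agree. The sum of the averages of $H(Dz)$ over these boundaries is at most $c(e_{d-1}+\eta)$. By \eqref{range}, either $d\le4$ or $d>2k$. If $\eps_0$ is small, Theorem \ref{ext} therefore applies to $z(\delta\,\cdot)/\delta$ on each rescaled cell. It gives
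\[
e_d\le c(e_{d-1}+\eta)\le c\eta ,
\]
and it increases the distance from $Y$ by at most $c\delta$. At the end,
\[
\int_{\partial Q\times(0,\delta)}H(Dz)=\delta^ne_n\le c\,\delta X .
\]
We transplant $z$ to the two sides of $\partial Q$ by the bi-Lipschitz maps $(x,t)\mapsto a+(1\pm t/4)(x-a)$ and extend by zero. This defines $w_\pm$.
\end{proof}

\medskip
\noindent\emph{Step 2: Caccioppoli's inequality.}
From now on, constants also depend on $F$, $\N$ and the bound $M$. For an affine map $l$ and concentric balls, we write
\[
\E(l,\rho):=\mint_{B_\rho}H(Du-Dl)\,dx,\qquad\D(l,\rho):=\mint_{B_\rho}\frac{|u-l|^2}{\rho^2}\,dx .
\]

\begin{lemma}\label{cacc}
For all $M$ and $\delta$ there is $\eps_1>0$ with the following property. Let $u$ be a local minimizer, let $B_{\kappa r}\Subset\Omega$, and let $l$ be affine with $|Dl|\le M$. If $\E(l,\kappa r)+\D(l,\kappa r)+\kappa r\le\eps_1$, then
\[
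\E(l,r)\le c\,\delta\,\E(l,\kappa r)+\frac c\delta\,\D(l,\kappa r)+cr^2 ,
\]
where $c$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Put $A:=Dl$, $w:=u-l$, $\E:=\E(l,\kappa r)$ and $\D:=\D(l,\kappa r)$. We may assume that $\eps_1\le1$. Let $y_0$ and $P_0$ be as in Lemma \ref{EL} for the ball $B_{\kappa r}$. By \eqref{tangent} and $\D\le1$, we have $|l-y_0|\le cr$ on $B_{\kappa r}$.

Take $\eta\in C_c^\infty(B_{\kappa r})$ with $\int\eta=1$ and $|\eta|+r|D\eta|\le cr^{-n}$. Then $A=\int\eta\,Du\,dx+\int w\otimes D\eta\,dx$, and \eqref{tangent} gives
\begin{equation}\label{tilt}
|(I-P_0)A|\le c\big(r+\D^{1/2}\big).
\end{equation}

For $\eps_1$ small, Lemma \ref{glue} applies to $w$ with $Y:=\N-l(\overline{B_{\kappa r}})$. It provides $Q$ and $w_\pm$ with
\begin{equation}\label{wpm}
\int H(Dw_\pm)\,dx\le cr^n\left(\delta\E+\frac{\D}{\delta}\right).
\end{equation}
The oscillation of $l$ on $B_{\kappa r}$ is at most $cr$, so $\dist(l+w_-,\N)\le cr$ in $Q$. Hence, for $\eps_1$ small, the map $v:=\Pi(l+w_-)$ takes its values in $\N$. It agrees with $u$ on $\partial Q$. We have
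\[
Dv-A=D\Pi(l+w_-)Dw_-+\zeta,\qquad\zeta:=\big[D\Pi(l+w_-)-P_0\big]A-(I-P_0)A .
\]
By \eqref{tilt}, $|\zeta|\le c\min\{1,|w_-|+r+\D^{1/2}\}$. Since $w_-$ vanishes on $\frac12Q$, Poincar\'e's inequality and \eqref{alg} yield
\begin{equation}\label{vest}
\int_QH(Dv-A)\,dx\le c\int_QH(Dw_-)\,dx+cr^n(r^2+\D).
\end{equation}
In particular $v$, extended by $u$ outside $Q$, is an admissible competitor. As $\int_QDv\,dx=\int_QDu\,dx$, minimality gives
\[
\int_QF_A(Dw)\,dx\le\int_QF_A(Dv-A)\,dx .
\]

We now use \eqref{assF}$_2$ with the map equal to $w$ in $Q$ and to $w_+$ outside $Q$. Together with \eqref{taylor}, this gives
\begin{align*}
\nu(M)\int_QH(Dw)\,dx&\le\int_QF_A(Dw)\,dx+\int_{\R^n\setminus Q}F_A(Dw_+)\,dx\\
&\le c\int_QH(Dv-A)\,dx+c\int_{\R^n\setminus Q}H(Dw_+)\,dx .
\end{align*}
The assertion follows from \eqref{wpm}, \eqref{vest} and $B_r\subset Q$.
\end{proof}

\medskip
\noindent\emph{Step 3: Decay of the excess.}
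Set
\[
U(x,r):=\mint_{B_r(x)}H\big(Du-(Du)_{B_r(x)}\big)\,dy+r .
\]

\begin{lemma}\label{decay}
For every $M$ there is $c_*\equiv c_*(M)$ with the following property. For each $\tau=\kappa^{-i}$, $i\ge1$, there is $\eps_2>0$ such that, for every local minimizer $u$ and every $B_r(x)\Subset\Omega$,
\[
|(Du)_{B_r(x)}|\le M\ \text{ and }\ U(x,r)\le\eps_2\quad\Longrightarrow\quad U(x,\tau r)\le c_*\tau\,U(x,r).
\]
\end{lemma}

\begin{proof}
Suppose that the statement fails for some $\tau=\kappa^{-i}$, with $c_*$ to be chosen below. Then there are local minimizers $u_j$ and balls $B_j=B_{r_j}(x_j)$ such that $A_j:=(Du_j)_{B_j}$ satisfies $|A_j|\le M$, and
\begin{equation}\label{contra}
\lambda_j^2:=U_j(x_j,r_j)\to0,\qquad U_j(x_j,\tau r_j)>c_*\tau\lambda_j^2 .
\end{equation}
Note that $r_j\le\lambda_j^2$. The maps
\[
v_j(y):=\frac{u_j(x_j+r_jy)-(u_j)_{B_j}-r_jA_jy}{r_j\lambda_j},\qquad|y|<1,
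\]
have zero average and satisfy $\mint|Dv_j|^2\,dy\le1$. Let $P_j$ be the projections given by Lemma \ref{EL}. Passing to a subsequence, we have $A_j\to A$, $P_j\to P$, and $v_j\to v$ weakly in $W^{1,2}$ and strongly in $L^2$.

By \eqref{tangent}, $\|(I-P_j)Dv_j\|_{L^1}\le cr_j/\lambda_j\to0$. Hence $v$ takes its values in the range $V$ of the orthogonal projection $P$. Given a smooth $V$-valued map $\varphi$ with compact support in the unit ball, we apply \eqref{approx} to $r_jP_j\varphi((x-x_j)/r_j)$ and divide by $\lambda_j$. In the limit,
\[
\int\partial^2F(A)Dv\cdot D\varphi\,dy=0 .
\]
This is a Legendre--Hadamard system with constant coefficients for $V$-valued maps. The interior estimates for such systems \cite[Chapter 10]{Gi} show that $v$ is smooth and that
\begin{equation}\label{lin}
|Dv(0)|\le c,\qquad\mint_{B_\rho(0)}|v(y)-v(0)-Dv(0)y|^2\,dy\le c\rho^4\quad\text{for }0<\rho\le1 .
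\end{equation}

Define affine maps $l_j$ by
\[
l_j(x_j+r_jy):=(u_j)_{B_j}+r_jA_jy+r_j\lambda_j\big(v(0)+Dv(0)y\big).
\]
For large $j$ we have $|Dl_j|\le M+1$. Let $\E_j$ and $\D_j$ be the quantities of Step 2 for $u_j$, on balls centred at $x_j$. By \eqref{alg} and \eqref{lin}, for every $m\ge0$,
\[
a_m:=\limsup_{j\to\infty}\frac{\E_j(l_j,\kappa^{-m}r_j)}{\lambda_j^2}\le c\kappa^{mn},\qquad
\limsup_{j\to\infty}\frac{\D_j(l_j,\kappa^{-m}r_j)}{\lambda_j^2}\le c\kappa^{-2m}.
\]
For fixed $m$ and $\delta$, the smallness condition of Lemma \ref{cacc} is therefore satisfied when $j$ is large. Since $r_j^2/\lambda_j^2\to0$, we obtain
\[
a_{m+1}\le c\,\delta\,a_m+\frac c\delta\,\kappa^{-2m}.
\]
We fix $\delta$ so that $c\,\delta\le\kappa^{-2}/2$. By induction, $a_m\le c\kappa^{-2m}$ with $c$ independent of $m$.

By \eqref{alg} and Jensen's inequality, replacing $Dl_j$ by the average of $Du_j$ increases $\E_j(l_j,\tau r_j)$ by at most a constant factor, for large $j$. Therefore
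\[
\limsup_{j\to\infty}\frac{U_j(x_j,\tau r_j)}{\lambda_j^2}\le c\tau^2+\tau\le(c+1)\tau ,
\]
with $c$ independent of $\tau$. This contradicts \eqref{contra} if $c_*:=c+2$.
\end{proof}

\medskip
\noindent\emph{Step 4: Smoothness near a point satisfying \eqref{regpoint}.}
Let $x_0$ satisfy \eqref{regpoint}, and let $M$ be larger than the upper limit appearing there. Choose $\tau=\kappa^{-i}$ with $c_*(M+1)\tau\le\tau^{1/2}$, and let $\eps_2$ be the corresponding constant of Lemma \ref{decay}. Pick $\eps\in(0,\eps_2]$ such that
\[
\tau^{-n/2}\eps^{1/2}\sum_{m\ge0}\tau^{m/4}\le1 .
\]
There is a radius $r$ with $B_r(x)\Subset\Omega$, $|(Du)_{B_r(x)}|<M$ and $U(x,r)<\eps$ for $x=x_0$. By continuity, the same holds for all $x$ near $x_0$. Since
\[
|(Du)_{B_{\tau\rho}(x)}-(Du)_{B_\rho(x)}|\le\tau^{-n/2}U(x,\rho)^{1/2},
\]
Lemma \ref{decay} and induction give
\[
|(Du)_{B_{\tau^mr}(x)}|\le M+1,\qquad U(x,\tau^mr)\le\tau^{m/2}\eps\qquad\text{for all }m\ge0 .
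\]
By Campanato's theorem, $u$ is of class $C^{1,1/4}$ near $x_0$.

Near $x_0$ we may now write $u=\chi\circ\tilde u$, where $\chi$ is a local parametrization of $\N$. The map $\tilde u$ is an unconstrained $C^{1,1/4}$ extremal for the smooth integrand $(y,\xi)\mapsto F(D\chi(y)\xi)$. Since $D\chi$ is injective, this integrand satisfies the Legendre--Hadamard condition, uniformly on compact sets. Difference quotients and Schauder estimates \cite[Chapter 10]{Gi} show that $\tilde u$ is smooth, and hence so is $u$.

\medskip
\noindent\emph{Step 5: The singular set.}
Let $\Omega_u$ be the set of points satisfying \eqref{regpoint}. By Step 4, it is exactly the set of points near which $u$ is smooth, so it is open. The function $A\mapsto H(Du(x)-A)$ is a polynomial whose coefficients are locally integrable functions of $x$. If $x_0$ is a Lebesgue point of $Du$ and of all these coefficients, then $(Du)_{B_r(x_0)}\to Du(x_0)$ and
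\[
\mint_{B_r(x_0)}H\big(Du-(Du)_{B_r(x_0)}\big)\,dx\longrightarrow H(0)=0 .
\]
Thus almost every point belongs to $\Omega_u$, and the proof is complete. \qed

\section{Proof of Proposition \ref{sing}}\label{singsec}

We adapt the null Lagrangian argument of Lin \cite{Li}. The map $u_0$ has locally finite energy, because $|x'|^{-4}$ is locally integrable in $\R^5$. Let $v\in W^{1,H}_{\rm loc}(\R^n)$ take its values in $\Sp^4$ and agree with $u_0$ outside a ball $B$.

The $5\times5$ matrix $\xi:=D_{x'}v$ has rank at most four. Let $\lambda_1,\dots,\lambda_4$ be its four largest singular values. The trace of a matrix is at most the sum of its singular values, so
\[
\tr\Lambda_2\xi\le\sum_{i<j}\lambda_i\lambda_j\le\frac32|\xi|^2,\qquad
\tr\Lambda_4\xi\le\lambda_1\lambda_2\lambda_3\lambda_4\le\frac16|\Lambda_2\xi|^2 .
\]
Hence
\begin{equation}\label{calib}
|Dv|^2+|\Lambda_2Dv|^2\ge\frac23\tr\Lambda_2D_{x'}v+6\tr\Lambda_4D_{x'}v .
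\end{equation}
Equality holds for $v=u_0$, because $u_0$ depends only on $x'$ and $D_{x'}u_0$ is a positive multiple of an orthogonal projection of rank four.

It remains to show that every minor of order two or four has the same integral over $B$ for $v$ and for $u_0$. Such a minor of $Dv$ is a coefficient of a product $\alpha\wedge\beta$, where $\alpha$ and $\beta$ are closed $L^2_{\rm loc}$ forms of the type $dv^i$ or $dv^i\wedge dv^j$. Let $\alpha_0,\beta_0$ be the corresponding forms for $u_0$. Then
\[
\alpha\wedge\beta-\alpha_0\wedge\beta_0=(\alpha-\alpha_0)\wedge\beta+\alpha_0\wedge(\beta-\beta_0).
\]
Each term on the right is a product of two closed $L^2_{\rm loc}$ forms on $\R^n$, one of which has compact support. By mollification, the Poincar\'e lemma and Stokes' theorem, its coefficients have zero integral. Integrating \eqref{calib} over $B$ now gives $\mathcal S(v,B)\ge\mathcal S(u_0,B)$. \qed

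\end{document}
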